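\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Ricci flows with prescribed singular times]{Construction of local Ricci flows with an arbitrary closed set of singular times}
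\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Ricci flow in dimension $n\geq5$. For doubly warped metrics it is a parabolic system in one space variable, which has a Ricci-flat cone as a singular stationary solution. Given any closed set $\Kc\subset[0,1]$, we construct a solution which equals the cone at every time of $\Kc$, and which is a smooth flow on a compact manifold with boundary on each complementary interval. The singularities form by concentration of B\"ohm's Ricci-flat metric. The solution is noncollapsed and has bounded scalar curvature. One of two fillings of the cone can be chosen on each interval, and if the choice is always the same, the solution is a limit of smooth Ricci flows. In particular, the singular times can form a Cantor set of any dimension, or of positive measure. We prescribe the scale of the concentrating metric and solve the flow as a Cauchy problem in the space variable. A first integral of the steady soliton equation removes the only growing mode of that problem, and a Cauchy--Kovalevskaya estimate carries the solution from the concentration scale to the unit scale.
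\end{abstract}

\maketitle

\section{Introduction.}

A family of Riemannian metrics $g(t)$ on an $n$-dimensional manifold is a Ricci flow if
\begin{equation}\label{RF}
\pd_tg=-2\Ric(g).
\end{equation}
A singularity at time $T$ is said to be of Type I if $(T-t)\sup|\Rm|$ stays bounded as $t\uparrow T$, and of Type II if it does not. Fix integers $p,q\geq2$, set $N=p+q$ and $n=N+1$, and consider the metrics
\begin{equation}\label{ansatz}
\hat g=ds^2+e^{2A(s,t)}g_{\Sb^p}+e^{2B(s,t)}g_{\Sb^q}.
\end{equation}
Up to the diffeomorphisms generated by a radial vector field $f(s,t)\pd_s$, equation \eqref{RF} becomes
\begin{equation}\label{AB}
\left\{\begin{aligned}
A_t&=A''+\xi A'-(p-1)e^{-2A},\\
B_t&=B''+\xi B'-(q-1)e^{-2B},\\
\xi'&=-pA'^2-qB'^2,\qquad\xi=pA'+qB'+f,
\end{aligned}\right.
\end{equation}
where $'=\pd_s$. This system has a scale invariant stationary solution, the Ricci-flat cone
\begin{equation}\label{cone}
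g_*=ds^2+\frac{p-1}{N-1}s^2g_{\Sb^p}+\frac{q-1}{N-1}s^2g_{\Sb^q},
\end{equation}
whose curvature is unbounded at the tip. B\"ohm \cite{Bo} found complete Ricci-flat metrics on $\Rb^{p+1}\times\Sb^q$ and on $\Sb^p\times\Rb^{q+1}$ which are asymptotic to it.

In dimension three, Kleiner and Lott \cite{KL1} constructed a Ricci flow through singularities from any closed manifold, and showed in \cite{KL2} that its set of singular times has Minkowski dimension at most $\frac12$. Li \cite{Li} proved that the $\frac12$-dimensional Hausdorff measure of this set vanishes, and conjectured that the set is finite.

In higher dimensions, Bamler \cite{Ba} proved that the singular set of a noncollapsed limit of Ricci flows has parabolic codimension at least four. Fang and Li \cite{FL} established parabolic rectifiability for the cylindrical singularities, and for all singularities when $n=4$. These results leave open which sets of times can occur, and there are few examples. The flows of Feldman, Ilmanen and Knopf \cite{FIK} and of Angenent and Knopf \cite{AK} pass through a cone at a single time. Those of \cite{AK} are of the form \eqref{ansatz} with $p+q\leq8$, and can change topology at that time. Stolarski \cite{St} constructed closed flows whose first singularity is of Type II and is modeled on \eqref{cone}, when one of the spheres has dimension at least ten. His work follows that of Vel\'azquez \cite{Ve} on mean curvature flow. A static cone is of course singular at all times. We know of no earlier example, even a local one, with infinitely many separate singular times in a compact region of space-time.

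For some other equations it is known that the singular set can be arbitrary once the equation is perturbed. Simon \cite{Si} realized every closed subset of a plane as the singular set of a stable minimal hypersurface, and Tsiamis \cite{Ts} did the same for the first singular set of a mean curvature flow. Both choose a smooth ambient metric adapted to the set. Equation \eqref{RF} contains no background structure which could be adapted in this way.

\medskip

We show that, in every dimension $n\geq5$, the local Ricci flow nevertheless puts no restriction on the singular times other than that they form a closed set. Let
$$\Mc=(0,\tfrac12]\times\Sb^p\times\Sb^q,\qquad X_+=\Db^{p+1}\times\Sb^q,\qquad X_-=\Sb^p\times\Db^{q+1},$$
where $\Db^m$ is a closed ball in $\Rb^m$. We call $\{0\}\times\Sb^q$ and $\Sb^p\times\{0\}$ the \emph{cores} of $X_+$ and $X_-$.

\begin{theorem}[Existence of Ricci flows with prescribed singular times]\label{thm1}
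Let $p,q\geq2$ and let $\Kc\subset[0,1]$ be any nonempty closed set. For each connected component $I$ of $[0,1]\setminus\Kc$, choose $X_I\in\{X_+,X_-\}$. Fix $\delta>0$ and $k\in\mathbb N$. Then there is a smooth solution $g(t)$, $t\in[0,1]$, of \eqref{RF} on $\Mc$ with the following properties.

$(i)$ (Singular times) For $t\in\Kc$, $(\Mc,g(t))$ is isometric to a region $\{0<s\leq s(t)\}$ of the cone \eqref{cone}.

$(ii)$ (Regular times) For each $I$, there is a diffeomorphism from $\Mc$ onto the complement of the core of $X_I$ under which $g$ extends to a smooth Ricci flow on $X_I\times I$. The core is a round sphere of radius $\lambda(t)$, and
\begin{equation}\label{rate}
\lambda(t)\leq e^{-1/\dist(t,\Kc)},\qquad\lambda(t)^{-2}\lesssim\max_{X_I}|\Rm_{g(t)}|\lesssim\lambda(t)^{-2}.
\end{equation}

$(iii)$ (Scalar curvature and volume) We have $|\Scal|\leq\delta$ on $\Mc\times[0,1]$. In each time slice, every ball of radius $r$ which does not meet the boundary $\{s=\frac12\}$ has volume $\gtrsim r^n$.

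$(iv)$ (Behavior near the boundary) On $\{\frac14\leq s\leq\frac12\}\times[0,1]$, the space-time $C^k$ norm of $g-g_*$ is at most $\delta$.

The implicit constants depend only on $p$ and $q$.
\end{theorem}

Our second result shows that the same sets occur for limits of smooth flows.

\begin{theorem}[Approximation by smooth flows]\label{thm2}
Suppose that $X_I=X_+$ for all $I$, and identify $\Mc$ with the complement of the core of $X_+$ by polar coordinates. Then the flow $g$ of Theorem \ref{thm1} is the limit in $C^\infty_{loc}(\Mc\times[0,1])$ of smooth Ricci flows $g_j$ on $X_+\times[0,1]$ which all satisfy $(iii)$ and $(iv)$. The sequence $\max_{X_+}|\Rm_{g_j(t)}|$ tends to infinity if $t\in\Kc$, and is bounded if $t\notin\Kc$.
\end{theorem}

\begin{remark}
The set $\Kc$ can be a Cantor set of any Hausdorff dimension in $[0,1]$, or a nowhere dense set of positive measure. If $p\neq q$, then $X_+$ and $X_-$ are not homotopy equivalent, so the topology can change infinitely often in finite time.
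\end{remark}

\begin{remark}
The theorems are local. The manifolds have a boundary, and the boundary values come out of the construction. Thus no interior argument can give finiteness, or any bound on the size, of the set of singular times when $n\geq5$, even for noncollapsed flows with bounded scalar curvature. We do not prove that such sets occur on closed manifolds, and we say nothing about $n=3,4$. By $(iv)$, one can interpolate between $g$ and $g_*$ and so extend $g$ to the whole cone. The extension solves \eqref{RF} up to a smooth error, as small as we wish, supported in $\{\frac14\leq s\leq\frac12\}$.
\end{remark}

\begin{remark}
By \eqref{rate}, the singularity at the end of each interval $I$ is of Type II. The proof shows that $g(t)$ is bi-Lipschitz to a ball in B\"ohm's metric with core of radius $\lambda(t)$, with a constant which tends to $1$ as $t\to\Kc$. The collapse can be made as fast as we please, see Remark \ref{rem:fast}.
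\end{remark}

\begin{remark}
For $\Kc=\{1\}$ we obtain a smooth flow on a compact manifold with boundary, of any dimension $n\geq5$, which forms an interior singularity with bounded scalar curvature. On closed manifolds, this was recently shown to be possible in sufficiently high dimension \cite{O1} and impossible in dimension four \cite{O2}.
\end{remark}

\noindent\textbf{- Notation.} We write $a\lesssim b$ or $a=O(b)$ if $|a|\leq Cb$ with $C$ depending only on $p$ and $q$. On $\Cb^m$ we use the maximum norm. We set
$$V=pA+qB,\qquad H=V'.$$
For a positive function $\lambda(t)$, called the \emph{scale}, we write
$$\mu=\frac{\lambda_t}{\lambda},\qquad y=\frac s\lambda.$$

\noindent\textbf{- Strategy of the proof.} The argument has five parts.

\noindent$(i)$ \underline{\textit{Evolution in the space variable.}} We prescribe the radius $\lambda(t)$ of the core and solve \eqref{AB} outward in $s$. For the heat equation, this way of producing solutions which are flat in time goes back to Tychonoff \cite{Ty}. It is used in control theory \cite{MRR,LR}. It requires no stability of the cone under the flow, which is why all $p,q\geq2$ are allowed.

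\noindent$(ii)$ \underline{\textit{Removal of the growing mode.}} Without its time derivatives, \eqref{AB} is the steady soliton system. Its linearization at the cone has one mode which grows like $s^2$. This mode is measured by the first integral $\Theta=\Scal+f^2$ of steady solitons \cite{Ha,Iv}. We take the time dependent version of $\Theta$ as an unknown in place of $\xi$. Its value at the core is a second free function. We choose it so that the scalar curvature vanishes on the core, and then $\Theta$ is small away from the core.

\noindent$(iii)$ \underline{\textit{Inner region.}} Fix a time $t_0$ and write $\lambda(t_0)=e^{-L}$. We work on a complex disc of radius $\sim\rho$ around $t_0$, where $\rho^{-1}\ll L$. For $y\leq e^{\kappa L}$, with $\kappa$ small, the solution is a small perturbation of B\"ohm's metric.

\noindent$(iv)$ \underline{\textit{Outer region.}} At the end of the inner region, the solution is $e^{-\kappa L/3}$-close to the cone. We move the Cauchy data to a line $s=\textup{const}$ and continue up to $s=1$. This distance is far larger than the parabolic length $\sqrt\rho$, and covering it costs a factor $e^{O(1/\rho)}$. Since $\rho^{-1}\ll L$, we can afford it.

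\noindent$(v)$ \underline{\textit{Passage through $\Kc$.}} We choose $\lambda$ analytic outside $\Kc$ and exponentially small near $\Kc$. The difference between the solution and the cone then vanishes to infinite order on $\Kc$, so the solutions on the different intervals fit together smoothly.

\medskip

Section \ref{sec2} contains the first order system, its stationary solutions, the admissible scales and the approximate solution. In Section \ref{sec3} we state the existence result for a prescribed scale (Proposition \ref{main}) and deduce both theorems from it. That proposition is proved in Section \ref{sec4}, by three applications of an estimate established in Appendix \ref{app}.

\section{Construction of an approximate solution.}\label{sec2}

\subsection{A first order system in the space variable.}
We introduce the scale invariant unknown
$$U=(u,v,P,Q)=(A-\log s,\ B-\log s,\ sA',\ sB'),$$
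and the functions
\begin{align*}
\Xi(U,\omega)&=\big(\omega+pP^2+qQ^2+p(p-1)e^{-2u}+q(q-1)e^{-2v}\big)^{1/2},\\
\Fc(U,\omega)&=\big(P-1,\ Q-1,\ (1-\Xi)P+(p-1)e^{-2u},\ (1-\Xi)Q+(q-1)e^{-2v}\big).
\end{align*}
The system that we solve is
\begin{equation}\label{S}
\left\{\begin{aligned}
s\pd_sU&=\Fc(U,s^2\Theta)+s^2(0,0,u_t,v_t),\\
s\pd_s\Theta&=-2(pPu_t+qQv_t).
\end{aligned}\right.
\end{equation}
For real solutions we always require the expression under the square root to be positive.

\begin{lemma}[Reduction of the flow]\label{lem:red}
Let $(U,\Theta)$ be a smooth real solution of \eqref{S}, and set
\begin{equation}\label{deff}
\xi=\frac{\Xi(U,s^2\Theta)}s,\qquad f=\xi-H.
\end{equation}
Then the metric \eqref{ansatz} solves
\begin{equation}\label{RFf}
\pd_t\hat g=-2\Ric(\hat g)+\mathcal L_{f\pd_s}\hat g,
\end{equation}
and we have
\begin{equation}\label{ids}
\Scal=f'+Hf-V_t=\Theta-2V_t-f^2,\qquad f'+\xi f=\Theta-V_t.
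\end{equation}
\end{lemma}

\begin{proof}
The Ricci tensor of \eqref{ansatz} is diagonal. Its eigenvalues along $\pd_s$, $\Sb^p$ and $\Sb^q$ are
$$-H'-pA'^2-qB'^2,\qquad-A''-HA'+(p-1)e^{-2A},\qquad-B''-HB'+(q-1)e^{-2B}.$$
Hence \eqref{RFf} is equivalent to \eqref{AB}. The first line of \eqref{S} gives the first two equations of \eqref{AB}, and \eqref{deff} says that
$$\Theta=\xi^2-pA'^2-qB'^2-p(p-1)e^{-2A}-q(q-1)e^{-2B}.$$
Differentiating and using these two equations, we find
$$\Theta'+2(pA'A_t+qB'B_t)=2\xi\,(\xi'+pA'^2+qB'^2).$$
Since $\xi>0$, the second line of \eqref{S} gives the third equation of \eqref{AB}.

The trace of \eqref{RFf} is $\Scal=f'+Hf-V_t$. We also have $\Ric(\pd_s,\pd_s)=f'$, and the eigenvalues above give
$$\Scal-2f'=\xi^2-\Theta-H^2=2Hf+f^2-\Theta.$$
These two identities imply \eqref{ids}.
\end{proof}

\subsection{Structure of the stationary solutions.}
The cone \eqref{cone} corresponds to $\Theta=0$ and to the zero of $\Fc(\cdot,0)$ given by
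$$U_*=(u_*,v_*,1,1),\qquad e^{2u_*}=\frac{p-1}{N-1},\qquad e^{2v_*}=\frac{q-1}{N-1}.$$
By \cite{Bo}, there is a complete Ricci-flat metric
$$g_0=dy^2+a_0(y)^2g_{\Sb^p}+b_0(y)^2g_{\Sb^q}\quad\text{on }\Rb^{p+1}\times\Sb^q,\qquad a_0'(0)=b_0(0)=1.$$
The function $a_0$ is odd and $b_0$ is even. Both are real analytic, since Einstein metrics are analytic in normal coordinates \cite{DK}. We denote by $U_0(x)=(u_0,v_0,P_0,Q_0)$ the corresponding unknown, as a function of $x=\log y\in\Rb$.

\begin{lemma}[Development of B\"ohm's metric]\label{lem:bohm}
We have $\pd_xU_0=\Fc(U_0,0)$ and $\Xi(U_0,0)=pP_0+qQ_0$. Moreover:

$(i)$ (At the core) The functions $u_0$, $v_0+x$, $P_0-1$, $Q_0$ and $e^{-2v_0}$ are analytic in $y^2$ near $y=0$, and vanish there. We have $\pd_U\Fc(U_0,0)=M_-+O(\min(y^2,1))$, where the constant matrix $M_-$ has spectrum $\{0,-1,1-p\}$.

$(ii)$ (At infinity) The eigenvalues of $M_+=\pd_U\Fc(U_*,0)$ have real part at most $-1$, and
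$$|U_0(x)-U_*|\lesssim e^{-x/2}\qquad\text{for }x\geq0.$$

$(iii)$ (Uniform analyticity) There is $r_0>0$ such that $\Fc(U_0(x)+Z,\omega)$ and $\Fc(U_*+Z,\omega)$ are holomorphic for $|Z|,|\omega|<r_0$, with derivatives of each order bounded uniformly in $x$.
\end{lemma}

\begin{proof}
A Ricci-flat metric solves \eqref{AB} with $f=0$, and $\Theta=0$ by the computation leading to \eqref{ids}. Thus $H^2>0$, so $H>0$, and the first assertion follows.

$(i)$ The expansions follow from the parity of $a_0$ and $b_0$. At $y=0$ we have $\Xi=p$, and the linearization is
$$M_-(Z_1,Z_2,Z_3,Z_4)=\big(Z_3,\ Z_4,\ -(p-1)Z_1-pZ_3,\ -(p-1)Z_4\big).$$

$(ii)$ For a solution of $\pd_xZ=M_+Z$, the combinations $m_1=pZ_1+qZ_2$ and $m_2=Z_1-Z_2$ satisfy
$$\pd_x^2m_1+N\pd_xm_1+(N-1)m_1=0,\qquad\pd_x^2m_2+(N-1)\pd_xm_2+2(N-1)m_2=0.$$
As $N\geq4$, all characteristic roots have real part at most $-1$. So the rate of convergence follows once we know that $U_0\to U_*$.

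This convergence is due to B\"ohm, and we recall the argument. Here $'=\pd_y$. Let $w=A-B$, $\varrho=e^{V/N}$ and
$$S(w)=p(p-1)e^{-2qw/N}+q(q-1)e^{2pw/N}.$$
The function $S$ is positive, proper and strictly convex, and the equations give
$$\frac{N-1}N(\varrho H)^2=\frac{pq}N(\varrho w')^2+S(w),\qquad(\varrho H)'=-\frac{pq}N\varrho w'^2,\qquad w''+Hw'=-\frac N{2pq\varrho^2}\frac{dS}{dw}.$$
Hence $\varrho H=N\varrho'$ decreases to a positive limit, and $(w,\varrho w')$ is bounded for $y\geq1$. In the variable $\int dy/\varrho$, which tends to infinity, this pair solves an autonomous system with Lyapunov function $\varrho H$. By LaSalle's principle, $\varrho w'\to0$ and $w$ tends to the minimum point of $S$. Since $\varrho/y$ and $\varrho'$ have the same positive limit, $U_0$ converges and $P_0,Q_0\to1$. The limit is a zero of $\Fc(\cdot,0)$, so it is $U_*$.

$(iii)$ The functions $u_0$, $P_0$, $Q_0$ and $e^{-2v_0}$ are bounded on $\Rb$. The function $\Xi(U_0,0)$ is positive and has the limits $p$ and $N$ at $\mp\infty$.
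\end{proof}

\subsection{Admissible scales.}

\begin{definition}[Admissible scale]\label{def:adm}
Let $0<\eps<1\leq\Lambda$. A real analytic function $\lambda>0$ on an open set $I\subset\Rb$ is \emph{$(\eps,\Lambda)$-admissible} if, for each $t_0\in I$, there is $\rho\in(0,1]$ with the following properties, where $L=-\log\lambda(t_0)$.

$(i)$ The interval $|t-t_0|<65\rho$ lies in $I$, and $\log\lambda$ extends holomorphically to the disc $|t-t_0|<65\rho$, where it satisfies $|\log\lambda(t)+L|\leq\eps L$.

$(ii)$ $L\geq\Lambda/\rho$.
\end{definition}

\begin{lemma}[Scales with a given zero set]\label{lem:scale}
Let $d:\Rb\to[0,1]$ be $1$-Lipschitz. Then the formula
\begin{equation}\label{deflam}
-\log\lambda(t)=\frac{780\Lambda}\eps\int_\Rb\frac{dw}{(t-w)^2+d(w)^2}
\end{equation}
defines an $(\eps,\Lambda)$-admissible scale on $\{d>0\}$, with $\rho=\eps\,d(t_0)/780$. It satisfies $\lambda\leq e^{-\Lambda/d}$.
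\end{lemma}

\begin{proof}
Let $d_0=d(t_0)>0$ and $D_t(w)=(t-w)^2+d(w)^2$. By the Lipschitz condition,
$$\tfrac13D_{t_0}(w)\leq(t_0-w)^2+d_0^2\leq3D_{t_0}(w).$$
Hence the integral at $t_0$ lies between $\pi/(3d_0)$ and $3\pi/d_0$. This gives $L\geq\Lambda/\rho$ and the last assertion. If $t\in\Cb$ and $|t-t_0|<65\rho=\eps d_0/12$, then
$$|D_t-D_{t_0}|\leq2|t-t_0||t_0-w|+|t-t_0|^2\leq\frac\eps6\big((t_0-w)^2+d_0^2\big)\leq\frac\eps2D_{t_0}.$$
Therefore $|D_t^{-1}-D_{t_0}^{-1}|\leq\eps D_{t_0}^{-1}$. Integrating in $w$ gives property $(i)$.
\end{proof}

\subsection{Slowly modulated profile.}
We now specify the Cauchy data at $s=0$.

\begin{definition}[Regular solution]\label{def:reg}
A solution of \eqref{S} is \emph{regular with scale $\lambda$} if
$$Y=\big(u,\ v+\log(s/\lambda),\ P-1,\ Q\big)\qquad\text{and}\qquad\Theta$$
extend to $s=0$ as real analytic functions of $(s^2,t)$, with $Y(0,t)=0$ and $\Theta(0,t)=2q\mu(t)$.
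\end{definition}

\begin{lemma}[Properties of regular solutions]\label{lem:reg}
$(i)$ For a regular solution, $\hat g$ and $f\pd_s$ extend smoothly in space-time across the core of $\Db^{p+1}\times\Sb^q$, where $s$ is the radius in $\Db^{p+1}$. The core is totally geodesic and has radius $\lambda(t)$.

$(ii)$ Two regular solutions with the same scale coincide near $s=0$.
\end{lemma}

\begin{proof}
$(i)$ We have $e^A=se^{Y_1}$ and $e^B=\lambda e^{Y_2}$. Moreover $sf=\Xi-pP-qQ$ is analytic in $(s^2,t)$ and vanishes at $s=0$. These are the usual conditions for smoothness.

$(ii)$ Write $Y=\sum_{j\geq1}Y^{(j)}(t)s^{2j}$ and $\Theta=\sum_{j\geq0}\Theta^{(j)}(t)s^{2j}$. Note that $e^{-2v}=s^2\lambda^{-2}e^{-2Y_2}$ and $v_t=\mu+\pd_tY_2$. For $j\geq1$, the first line of \eqref{S} expresses $(2j-M_-)Y^{(j)}$ in terms of $\lambda$, the coefficients of index less than $j$, and their time derivatives. The matrix $2j-M_-$ is invertible. The second line expresses $2j\Theta^{(j)}$ in terms of $\mu$, $Y^{(1)},\dots,Y^{(j)}$ and their time derivatives. So all coefficients are determined.
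\end{proof}

\begin{lemma}[Construction of the approximate solution]\label{lem:app}
Let $\Gamma=2(N-pP_0-qQ_0)$. Then $\Gamma(-\infty)=2q$, $|\Gamma(x)|\lesssim\min(1,e^{-x/2})$, and
\begin{equation}\label{Gamma}
\pd_x\Gamma=2pP_0(P_0-1)+2qQ_0(Q_0-1).
\end{equation}
For any scale $\lambda$, the pair $U=U_0(\log y)$, $\Theta=\mu\Gamma(\log y)$ solves the second line of \eqref{S} exactly. If $s^2|\mu|$ is small, it solves the first line up to an error $O(s^2|\mu|)$.
\end{lemma}

\begin{proof}
The bounds follow from Lemma \ref{lem:bohm}. The third equation of \eqref{AB} for $g_0$ reads
$$\pd_x(pP_0+qQ_0)=pP_0+qQ_0-pP_0^2-qQ_0^2,$$
which is \eqref{Gamma}. For the modulated profile we have $u_t=-\mu(P_0-1)$ and $v_t=-\mu(Q_0-1)$, and the remaining assertions follow.
\end{proof}

The decay of $\Gamma$ is the reason for the choice $\Theta(0,t)=2q\mu$. Another choice would add a function of time to $\Theta$ at leading order. One of size $\mu$ is unbounded as $\lambda\to0$, and the term $s^2\Theta$ in \eqref{S} would then not be small for $s\sim1$.

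\section{Proof of Theorems \ref{thm1} and \ref{thm2} assuming a technical result.}\label{sec3}

\subsection{Solutions with a prescribed scale.}
The following proposition is proved in Section \ref{sec4}.

\begin{proposition}[Existence of a solution with prescribed scale]\label{main}
There are $\eps,c\in(0,\frac12)$ and $\Lambda_0\geq1$, depending only on $p$ and $q$, such that the following holds. Let $\Lambda\geq\Lambda_0$, and let $\lambda$ be $(\eps,\Lambda)$-admissible on an open interval $I$. Then \eqref{S} has a real analytic solution on $(0,1]\times I$ which is regular with scale $\lambda$ and has these properties.

$(i)$ (Global bounds) On $(0,1]\times I$,
\begin{equation}\label{glob}
|U-U_0(\log y)|\lesssim\lambda^c\min(y^2,1),\qquad|\Rm|\lesssim(s+\lambda)^{-2},\qquad|\Scal|+|f|\lesssim\lambda^c.
\end{equation}

$(ii)$ (Bounds away from the core) For $s_*\in(0,1]$ and $i,m\geq0$, there is $C=C(p,q,s_*,i,m)$ such that
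\begin{equation}\label{far}
\big|\pd_s^i\pd_t^m(u-u_*,\,v-v_*,\,f)\big|\leq C\lambda^c\qquad\text{on }[s_*,1]\times I.
\end{equation}

$(iii)$ (Continuity) Let $t_0\in I$, and let $\lambda_j$ be $(\eps,\Lambda)$-admissible scales with the same $\rho$ at $t_0$ as $\lambda$. If $\log\lambda_j\to\log\lambda$ uniformly on the disc of Definition \ref{def:adm}, then $(u_j,v_j,f_j)(s,t_0)\to(u,v,f)(s,t_0)$ for all $s\in(0,1]$.
\end{proposition}

The proof allows any sufficiently small $\eps$, so we may take constants which work for both $(p,q)$ and $(q,p)$. Admissibility implies $\lambda\leq e^{-\Lambda}$. The factor $\lambda^c$ is therefore as small as we wish if $\Lambda$ is large, and we fix $\Lambda$ large in terms of $p$, $q$, $\delta$ and $k$.

\subsection{Passage through the singular times.}
Let $d=\min(1,\dist(\cdot,\Kc))$, and define $\lambda$ on $\Rb\setminus\Kc$ by \eqref{deflam}. On each component of $\Rb\setminus\Kc$ we take the solution of Proposition \ref{main}. If the component contains an interval $I$ with $X_I=X_-$, we exchange the roles of the two spheres. For $t\in\Kc$ we set $(u,v,f)=(u_*,v_*,0)$.

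By \eqref{far} and Lemma \ref{lem:scale}, each derivative of $(u-u_*,v-v_*,f)$ is bounded by $Ce^{-c/d(t)}$ on $[s_*,1]\times(\Rb\setminus\Kc)$. Extended by zero, it is continuous, and it is differentiable with vanishing differential at the points of $(0,1]\times\Kc$. By induction, $(u,v,f)$ is smooth on $(0,1]\times\Rb$, and it agrees with $(u_*,v_*,0)$ to infinite order on $(0,1]\times\Kc$. Equation \eqref{RFf} holds for $t\notin\Kc$ by Lemma \ref{lem:red}. It holds for $t\in\Kc$ because $g_*$ is Ricci-flat.

\subsection{Removal of the gauge and conclusion of Theorem \ref{thm1}.}\label{sec:gauge}
For $s\in(0,\frac12]$, define $\Phi_t(s)$ by
$$\pd_t\Phi_t(s)=-f(\Phi_t(s),t),\qquad\Phi_0(s)=s.$$
By \eqref{glob} we have $|f|\leq\frac18$, so $\Phi_t(s)\leq\frac58$ for $t\in[0,1]$. We must show that no trajectory reaches the tip. For this we use the enclosed volume
$$\Vc(s,t)=\int_0^se^{V(s',t)}ds'.$$
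By \eqref{glob} and Lemma \ref{lem:bohm}, we have $s^N\lesssim e^V\lesssim(s+\lambda)^N$, where $\lambda=0$ on $\Kc$. Hence
\begin{equation}\label{vol}
s^n\lesssim\Vc(s,t)\lesssim s.
\end{equation}
For $s\geq\lambda$ we also have $|U-U_*|\lesssim\lambda^c+(\lambda/s)^{1/2}$. So $\Vc$ differs from its value for the cone by $O(\lambda^c)=O(e^{-c/d(t)})$, uniformly in $s$. It follows that $\Vc$ is differentiable at the points of $(0,1]\times\Kc$, with $\pd_t\Vc=0$ there.

Thus $m(t)=\Vc(\Phi_t(s),t)$ is differentiable as long as the trajectory exists, and $m_t=0$ on $\Kc$. For $t\notin\Kc$, the first identity in \eqref{ids} gives
$$m_t=\int_0^{\Phi_t(s)}e^V(V_t-f'-Hf)\,ds'=-\int_0^{\Phi_t(s)}e^V\Scal\,ds'.$$
Since $|\Scal|\leq1$, we get $|m_t|\leq m$ at all times. With \eqref{vol}, this yields
\begin{equation}\label{traj}
s^n\lesssim\Phi_t(s)\lesssim s^{1/n}\qquad\text{for }t\in[0,1].
\end{equation}
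So the trajectories exist on $[0,1]$, and $\Phi_t$ is a diffeomorphism from $(0,\frac12]$ onto $(0,\Phi_t(\frac12)]$. By \eqref{RFf},
$$g(t)=\Phi_t^*\hat g(t)$$
is a smooth solution of \eqref{RF} on $\Mc\times[0,1]$. We check its properties.

\noindent- \textit{Proof of $(i)$.} This holds by construction.

\noindent- \textit{Proof of $(ii)$.} Pick $t_I\in I$. We use $\Phi_{t_I}$ to identify $\Mc$ with the complement of the core in a copy of $X_I$. By Lemma \ref{lem:reg}, $\hat g$ and $f\pd_s$ are smooth across the core for $t\in I$. Hence so are $\Phi_t\circ\Phi_{t_I}^{-1}$ and the pulled back metric. The first bound in \eqref{rate} comes from Lemma \ref{lem:scale}, and the upper bound on the curvature from \eqref{glob}. The lower bound holds because the core is a totally geodesic round sphere of radius $\lambda$ and of dimension at least two.

\noindent- \textit{Proof of $(iii)$.} The scalar curvature is bounded in \eqref{glob}. The metric $g_0$ is complete, Ricci-flat and asymptotic to $g_*$, so it has Euclidean volume growth. By the Bishop--Gromov inequality, all its balls of radius $r$ have volume $\gtrsim r^n$. The same bound holds for its rescalings and for their limit $g_*$. For $t\notin\Kc$, \eqref{glob} shows that $\hat g(t)$ is $2$-bi-Lipschitz to a region of $\lambda^2g_0$, or of its counterpart on $\Sb^p\times\Rb^{q+1}$. The volume bound follows.

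\noindent- \textit{Proof of $(iv)$.} The trajectories starting in $[\frac14,\frac12]$ stay in $[\frac18,\frac58]$. There \eqref{far} makes $\hat g-g_*$ and $f$ as small as we wish in $C^{k+1}$, and so $\Phi_t$ is close to the identity in $C^{k+1}$.

This proves Theorem \ref{thm1}.\qed

\begin{remark}\label{rem:fast}
Let $\psi$ be any continuous function from $\Rb\setminus\Kc$ to $(0,1]$, extended by zero on $\Kc$. The function $d(t)=\inf_w(\psi(w)+|t-w|)$ is $1$-Lipschitz and vanishes exactly on $\Kc$. Using it in \eqref{deflam}, we obtain Theorem \ref{thm1} with the additional bound $\lambda\leq e^{-1/d}\leq\psi$.
\end{remark}

\subsection{Conclusion of Theorem \ref{thm2}.}
Define $\lambda_j$ by \eqref{deflam} with $d_j=\max(d,1/j)$ in place of $d$. It is admissible on all of $\Rb$. Proposition \ref{main} and the argument of Section \ref{sec:gauge}, with $t_I=0$, give smooth Ricci flows $g_j$ on $X_+\times[0,1]$. They satisfy $(iii)$ and $(iv)$, and $\max|\Rm_{g_j(t)}|$ is comparable to $\lambda_j(t)^{-2}$.

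If $t_0\in\Kc$, then $\lambda_j(t_0)\leq e^{-j}$, and $(u_j,v_j,f_j)(\cdot,t_0)\to(u_*,v_*,0)$ by \eqref{far}. If $t_0\notin\Kc$, then $d_j(t_0)=d(t_0)$ for large $j$. By dominated convergence and the proof of Lemma \ref{lem:scale}, $\log\lambda_j\to\log\lambda$ uniformly on the disc of Definition \ref{def:adm}. So part $(iii)$ of Proposition \ref{main} applies. This proves the assertion on the curvature, and it shows that $(u_j,v_j,f_j)\to(u,v,f)$ pointwise on $(0,1]\times\Rb$.

By \eqref{far}, the convergence holds in $C^\infty_{loc}$. Since \eqref{traj} is uniform in $j$, the corresponding diffeomorphisms converge as well. Hence $g_j\to g$ in $C^\infty_{loc}(\Mc\times[0,1])$.\qed

\section{Resolution of the Cauchy problem in the space variable.}\label{sec4}

We now prove Proposition \ref{main}. Fix $t_0\in I$, take $L$ and $\rho$ from Definition \ref{def:adm}, and write
$$t=t_0+\rho\tau,\qquad\lambda=e^{-L+\ell(\tau)},\qquad\mu=\rho^{-1}\pd_\tau\ell.$$
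Then $\ell(0)=0$. By Cauchy's inequality, for complex $\tau$ with $|\tau|<64$,
\begin{equation}\label{basic}
|\ell|\leq\eps L,\qquad\rho^{-1}\leq L/\Lambda\leq L,\qquad|\mu|\leq L^2.
\end{equation}
We choose, in this order, a small constant $\kappa$, a constant $\eps$ which is small compared with $\kappa$, and a large constant $\Lambda_0\geq\eps^{-2}$. The constants in $\lesssim$ and $O(\cdot)$ do not depend on them. Since $L\geq\Lambda_0$, we may assume that any fixed power of $L/\eps$ is much smaller than $e^{\eps L}$.

In each of the next three subsections, we write \eqref{S} in the form
\begin{equation}\label{CK}
\pd_xW=MW+F(x,\tau,W)+G(x,\tau,W)\pd_\tau W
\end{equation}
and apply Lemma \ref{lem:CK}. This requires bounds $\varphi$, $h$ and $\gamma$ for $|F(x,\tau,0)|$, $|\pd_WF|$ and $|G|$. Each application divides the radius of the disc in $\tau$ by four. We write $W=(W^1,W^2)\in\Cb^4\times\Cb$, and $W_1,W_2$ for the first two components of $W^1$. The equations are real for real $\tau$, and so are their solutions.

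\subsection{The inner region.}

\begin{lemma}[Solution near the core]\label{lem:in}
In the variables $x=\log y$ and $\tau$, the system \eqref{S} has an analytic solution for $x\leq\kappa L$ and $|\tau|<16$. It is regular with scale $\lambda$, and
\begin{equation}\label{est:in}
|U-U_0(x)|\lesssim e^{-3L/2}\min(y^2,1),\qquad|\Theta-\mu\Gamma(x)|\leq e^{-3L/4}.
\end{equation}
\end{lemma}

\begin{proof}
$\bullet$ \textit{Existence.} We set
$$U=U_0(x)+yW^1,\qquad\Theta=\mu\Gamma(x)+e^LW^2.$$
The time derivative at fixed $s$ is $\rho^{-1}\pd_\tau-\mu\pd_x$. Since $\pd_xu=P-1$ and $\pd_xv=Q-1$, we have
\begin{equation}\label{ut}
u_t=\rho^{-1}y\,\pd_\tau W_1-\mu(P-1),\qquad v_t=\rho^{-1}y\,\pd_\tau W_2-\mu(Q-1).
\end{equation}
With these expressions, \eqref{S} becomes
\begin{align*}
\pd_xW^1&=-W^1+y^{-1}\big[\Fc(U_0+yW^1,\lambda^2y^2\Theta)-\Fc(U_0,0)\big]+\lambda^2y\,(0,0,u_t,v_t),\\
\pd_xW^2&=e^{-L}\big[-2(pPu_t+qQv_t)-\mu\,\pd_x\Gamma\big].
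\end{align*}
This is \eqref{CK} with $M=\diag(M_--\mathrm{Id},0)$, and $e^{xM}$ is bounded for $x\geq0$. We take $x_0=-\infty$, $x_1=\kappa L$ and $r=e^{-L}$.

For $|W|<r$ we have $|\Theta|\lesssim L^2$. Since $y\leq e^{\kappa L}$, it follows that $|yW^1|+|\lambda^2y^2\Theta|\lesssim e^{-L}y$. So part $(iii)$ of Lemma \ref{lem:bohm} applies. By \eqref{Gamma}, the right side of the equation for $W^2$ vanishes when $W=0$. We read off that
\begin{align*}
|F(x,\tau,0)|&\lesssim|\lambda|^2|\mu|\,y,\\
|G|&\lesssim\rho^{-1}\big(|\lambda|^2y^2+e^{-L}y\big),\\
|\pd_WF|&\lesssim\min(y^2,1)+e^{-L}y+|\mu|\big(|\lambda|^2y^2+e^{-L}y\big)+e^L|\lambda|^2y.
\end{align*}
By \eqref{basic}, we may therefore take
\begin{equation}\label{bd:in}
\varphi\lesssim e^{-2L+3\eps L}y,\qquad\gamma\lesssim e^{-L/2}y,\qquad h\lesssim\min(y^2,1)+e^{-L/2}y.
\end{equation}
Integrating in $x$, we get $\int\varphi\lesssim e^{-2L+4\kappa L}$, $\int\gamma\lesssim e^{-L/4}$ and $\int h\lesssim\kappa L$. If $\kappa$ is small, Lemma \ref{lem:CK} gives a solution with
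\begin{equation}\label{W:in}
|W|\leq e^{-2L+O(\kappa L)}\leq e^{-7L/4}.
\end{equation}
This proves \eqref{est:in}, except for the factor $y^2$ when $y$ is small.

$\bullet$ \textit{Regularity at the core.} Put $Z=yW^1$ and $z=y^2$. For the unknown $(Z,W^2)$, the Picard map of Lemma \ref{lem:CK} is
$$(Z,W^2)\longmapsto\int_0^\infty\diag(e^{\sigma M_-},1)\,\Nc\big|_{ze^{-2\sigma}}\,d\sigma,$$
where
$$\Nc=\begin{pmatrix}\Fc(U_0+Z,\lambda^2z\Theta)-\Fc(U_0,0)-M_-Z+\lambda^2z(0,0,u_t,v_t)\\ e^{-L}\big[-2(pPu_t+qQv_t)-\mu\,\pd_x\Gamma\big]\end{pmatrix}.$$
The function $\Fc$ involves $v$ only through $e^{-2v}$. By Lemma \ref{lem:bohm} and \eqref{Gamma}, $\Nc$ is therefore holomorphic in $(z,\tau,Z,\pd_\tau Z,W^2)$ for small complex $z$. It vanishes when $z=0$ and $Z=\pd_\tau Z=0$.

Restrict to $y^2\leq z_1$, where $z_1>0$ is small and depends only on $p$ and $q$. Replace $z$ in $\Nc$ by $\zeta y^2$, with $\zeta\in\Cb$ and $|\zeta|\leq1$, and keep the relation $Z=yW^1$. The bounds \eqref{bd:in} still hold. So the Picard iterates converge uniformly in $\zeta$, and \eqref{W:in} holds for all $\zeta$.

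By induction, each iterate $(Z,W^2)$ is a holomorphic function of $(\zeta y^2,\tau)$ which vanishes when $\zeta y^2=0$. Hence the limit extends holomorphically to $\{|z|<z_1,\ |\tau|<16\}$ and vanishes at $z=0$. The Schwarz lemma completes the proof of \eqref{est:in}. Finally $z=s^2/\lambda(t)^2$ and $\Gamma(-\infty)=2q$, so the solution is regular with scale $\lambda$.
\end{proof}

\subsection{Change of the initial curve.}
Let
$$s_1=e^{-(1-\kappa)L}.$$
The inner region ends on the curve $s=s_1e^{\ell(\tau)}$. For complex $\tau$, this curve is far from the real axis and from the line $s=s_1$. By part $(ii)$ of Lemma \ref{lem:CK}, the inner solution extends analytically to a neighborhood of $(s,t)=(s_1,t_0)$. But we need its trace on $s=s_1$ on a full disc in $\tau$.

\begin{lemma}[Cauchy data on a fixed line]\label{lem:mid}
The functions $(U,\Theta)(s_1,t_0+\rho\tau)$ extend holomorphically to $|\tau|<4$, where they satisfy
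\begin{equation}\label{est:mid}
|U-U_*|+|\Theta|\leq e^{-\kappa L/3}.
\end{equation}
\end{lemma}

\begin{proof}
We use the variables $(\theta,\tau)$ defined by
$$s=s_1e^{(1-\theta)\ell(\tau)},\qquad0\leq\theta\leq1.$$
Then $\pd_\theta=-\ell\,s\pd_s$, and \eqref{S} gives
\begin{equation}\label{Smid}
\pd_\theta U=-\ell\big[\Fc(U,s^2\Theta)+s^2(0,0,u_t,v_t)\big],\qquad\pd_\theta\Theta=2\ell\,(pPu_t+qQv_t),
\end{equation}
where now
$$u_t=\rho^{-1}\pd_\tau u-(1-\theta)\mu(P-1),\qquad v_t=\rho^{-1}\pd_\tau v-(1-\theta)\mu(Q-1).$$
We solve \eqref{Smid} with the values of the inner solution at $x=\kappa L$ as data at $\theta=0$. Set $W=(U-U_*,e^{-\eps L}\Theta)$. By \eqref{est:in} and Lemmas \ref{lem:bohm} and \ref{lem:app}, the data satisfy $|W_0|\lesssim e^{-\kappa L/2}$ for $|\tau|<16$.

We take $M=0$ and $r=r_0$. Since $|s|^2\leq e^{-L}$, we have $F(\theta,\tau,0)=0$ and
$$|G|\lesssim|\ell|\rho^{-1}\big(|s|^2+e^{-\eps L}\big)\lesssim L^2e^{-\eps L},$$
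$$|\pd_WF|\lesssim|\ell|\big(1+|s|^2e^{\eps L}+|\mu||s|^2+|\mu|e^{-\eps L}\big)\lesssim\eps L.$$
Lemma \ref{lem:CK} gives an analytic solution for $|\tau|<4$, with $|W|\leq e^{-\kappa L/2+O(\eps L)}$. If $\eps$ is small compared with $\kappa$, this solution satisfies \eqref{est:mid}.

It remains to identify its value at $\theta=1$. Since $\ell(0)=0$, the points $(s_1e^{(1-\theta)\ell(\tau)},t_0+\rho\tau)$ are close to $(s_1,t_0)$ for small $\tau$, uniformly in $\theta\in[0,1]$. Evaluating the inner solution at these points, we obtain a second analytic solution of \eqref{Smid} with the same data. The two solutions have the same Taylor series at $\theta=0$. So they agree for small $\tau$ and all $\theta\in[0,1]$.
\end{proof}

\subsection{The outer region.}

\begin{lemma}[Solution up to the unit scale]\label{lem:out}
The system \eqref{S}, with the data of Lemma \ref{lem:mid}, has an analytic solution for $s_1\leq s\leq1$ and $|\tau|<1$. It satisfies
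\begin{equation}\label{est:out}
|U-U_*|+|\Theta|\leq e^{-\kappa L/4}.
\end{equation}
\end{lemma}

\begin{proof}
Here we take $x=\log s\in[\log s_1,0]$. In \eqref{S}, only $u$ and $v$ are differentiated in time, and their derivatives occur only in the equations for $P$, $Q$ and $\Theta$. We can therefore make $G$ small by putting small weights on the last three unknowns. Let
$$\chi=\Big(1+\frac s{\eps\rho}\Big)^{-1},\qquad\nu=\eps^2\rho\,s^\eps,\qquad E=\diag(1,1,\chi,\chi),$$
and set $W^1=E(U-U_*)$ and $W^2=\nu\Theta$. Then \eqref{S} becomes
\begin{align*}
\pd_xW^1&=(\pd_xE)E^{-1}W^1+E\,\Fc(U,s^2\Theta)+\rho^{-1}\chi s^2\,(0,0,\pd_\tau W_1,\pd_\tau W_2),\\
\pd_xW^2&=\eps W^2-2\rho^{-1}\nu\,(pP\,\pd_\tau W_1+qQ\,\pd_\tau W_2).
\end{align*}
We take $M=\diag(M_+,0)$, for which $e^{xM}$ is bounded on $x\geq0$ by Lemma \ref{lem:bohm}, and $r=e^{-\kappa L/8}$. By \eqref{basic},
\begin{equation}\label{weights}
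1\leq\chi^{-1},\ \nu^{-1}\leq e^{2\eps L}.
\end{equation}
So $|W|<r$ implies $|U-U_*|+|\Theta|\leq e^{-\kappa L/10}$. We have $F(x,\tau,0)=0$.

\noindent- \textit{Estimate for $G$.} Since $\chi\leq\eps\rho/s$, we may take $\gamma\lesssim\eps s+\eps^2s^\eps$. Then $\int\gamma\,dx\lesssim\eps$, which is as small as Lemma \ref{lem:CK} requires.

\noindent- \textit{Estimate for $\pd_WF$.} The weight $\chi$ contributes
$$|(\pd_xE)E^{-1}|+|EM_+E^{-1}-M_+|\lesssim\frac s{\eps\rho}.$$
The nonlinear terms contribute
$$\big|E\big(\pd_U\Fc(U,s^2\Theta)-M_+\big)E^{-1}\big|\lesssim\chi^{-1}e^{-\kappa L/10}\leq e^{-\kappa L/20}.$$
Only the last two components of $\Fc$ depend on $\Theta$, so the derivative of $E\Fc$ with respect to $W^2$ is $O(\chi s^2/\nu)=O(s^{1-\eps}/\eps)$. The equation for $W^2$ contributes $\eps$. The interval has length at most $L$, and hence
$$\int h\,dx\lesssim\frac1{\eps\rho}+Le^{-\kappa L/20}+\frac1\eps+\eps L\lesssim\eps L.$$
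In the last step we used $\rho^{-1}\leq L/\Lambda$ and $L\geq\Lambda\geq\eps^{-2}$.

By \eqref{est:mid} and Lemma \ref{lem:CK}, there is a solution with $|W|\leq e^{-\kappa L/3+O(\eps L)}$. Together with \eqref{weights}, this gives \eqref{est:out} if $\eps$ is small compared with $\kappa$.
\end{proof}

\subsection{Conclusion of Proposition \ref{main}.}
$\bullet$ \textit{Construction of the solution.} The inner and outer solutions are analytic near $(s_1,t_0)$ and have the same Cauchy data on $s=s_1$, so they agree near that point. Together they define a real analytic solution on $(0,1]\times J$, regular with scale $\lambda$, where $J$ is an open interval containing $t_0$. The expression under the square root in $\Xi$ is positive by \eqref{est:in} and \eqref{est:out}.

If two such intervals overlap, the two solutions agree near $s=0$ by Lemma \ref{lem:reg}. By analytic continuation they agree for all $s\in(0,1]$. We thus obtain a solution on $(0,1]\times I$. It suffices to prove the estimates at the arbitrary time $t_0$, where $\lambda=e^{-L}$. We take $c=\kappa/8$.

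$\bullet$ \textit{Proof of $(i)$.} The bound on $U-U_0$ is \eqref{est:in} for $s\leq s_1$. For $s\geq s_1$ it follows from \eqref{est:out} and from $|U_0-U_*|\lesssim e^{-\kappa L/2}$.

For $s\leq s_1$, we use \eqref{ut}, \eqref{est:in} and Cauchy's inequality in $\tau$ to get
$$u_t=-\mu(P_0-1)+O(e^{-L}),\qquad v_t=-\mu(Q_0-1)+O(e^{-L}).$$
Hence $2V_t=\mu\Gamma+O(e^{-L})$, and
$$|\Theta-2V_t|\lesssim e^{-3L/4},\qquad|\Theta|+|u_t|+|v_t|\lesssim L^2\qquad\text{for }s\leq s_1.$$
In the same way, \eqref{est:out} gives
$$|\Theta|+|u_t|+|v_t|\lesssim Le^{-\kappa L/4}\qquad\text{for }s\geq s_1.$$
Since $\xi>0$ and $f(0,t)=0$, the last identity in \eqref{ids} implies
$$|f|\leq\int_0^s|\Theta-V_t|\,ds'\lesssim s_1L^2+Le^{-\kappa L/4}\lesssim\lambda^c.$$
Then $\Scal=\Theta-2V_t-f^2=O(\lambda^c)$.

The eigenvalues of the curvature operator of \eqref{ansatz}, multiplied by $s^2$, are
$$P-P^2-s\pd_sP,\quad Q-Q^2-s\pd_sQ,\quad e^{-2u}-P^2,\quad e^{-2v}-Q^2,\quad-PQ.$$
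For $U_0$ they are $O(\min(y^2,1))$. By \eqref{S} and the bounds just proved, both $U-U_0$ and $s\pd_s(U-U_0)$ are $O(\min(y^2,1))$. Hence $|\Rm|\lesssim(s+\lambda)^{-2}$.

$\bullet$ \textit{Proof of $(ii)$.} Let first $s\geq\max(s_*,s_1)$. By \eqref{est:out} and Cauchy's inequality,
$$|\pd_t^m(U-U_*,\Theta)|\leq m!\,L^me^{-\kappa L/4}.$$
The system \eqref{S} expresses derivatives in $s$ through derivatives in $t$, and its right side vanishes at the cone. By induction, a derivative of order $i+m$ is bounded by $CL^{i+m}e^{-\kappa L/4}$, and hence by $C\lambda^c$. The same holds for $f$, which by \eqref{deff} is an analytic function of $(s,U,\Theta)$ vanishing at the cone.

If $s_*\leq s<s_1$, then $L$ and $\rho^{-1}$ are bounded in terms of $s_*$, and $\lambda^c$ is bounded below. It is then enough to bound the derivatives by a constant. In the variables $(x,\tau)$ of the inner region, this follows from \eqref{est:in}, Cauchy's inequality and the equation. The change of variables $x=\log s-\log\lambda(t)$ has bounded derivatives by \eqref{basic}.

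$\bullet$ \textit{Proof of $(iii)$.} We have $L_j\to L$, and $\ell_j\to\ell$ uniformly on $|\tau|<65$. In the inner problem, the end point and the functions $F$ and $G$ converge as $j\to\infty$, with common integrable bounds. By dominated convergence and induction, each Picard iterate converges, locally uniformly in $(x,\tau)$. The iterates approach the solutions at a rate independent of $j$, so the inner solutions converge.

The data of the second problem then converge, and the same argument applies to it and to the third. This gives the convergence of $(u_j,v_j,f_j)(s,t_0)$ for $s\neq s_1$. The point $s_1$ is covered by the equicontinuity in $(ii)$. Proposition \ref{main} is proved.\qed

\appendix
\section{A Cauchy--Kovalevskaya estimate.}\label{app}

We need a version of the abstract Cauchy--Kovalevskaya theorem of Nirenberg \cite{Nir} and Nishida \cite{Nis} in which the interval may be long and the growth of the solution is explicit. As in \cite{Ca}, we use a contraction in a norm whose radius of analyticity decreases.

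\begin{lemma}[Existence with a Gronwall bound]\label{lem:CK}
Let $M$ be a constant $m\times m$ matrix with $\sup_{x\geq0}|e^{xM}|<\infty$. There is $K=K(M)$ such that the following holds. Let $-\infty\leq x_0<x_1<\infty$, $R\geq1$ and $r>0$. Let $F$ and $G$ be continuous for $x\in(x_0,x_1]$, $|\tau|<4R$ and $|W|<r$, and holomorphic in $(\tau,W)$, with
$$|F(x,\tau,0)|\leq\varphi(x),\qquad|\pd_WF|\leq h(x),\qquad|G|\leq\gamma(x).$$
Here $\varphi$, $h$ and $\gamma$ are continuous and integrable on $(x_0,x_1]$. Let $W_0$ be holomorphic for $|\tau|<4R$, with $W_0=0$ if $x_0=-\infty$. Assume that
$$K\int\gamma\leq1,\qquad\eta:=Ke^{K\int h}\Big(\sup|W_0|+\int\varphi\Big)\leq r.$$

$(i)$ Equation \eqref{CK} has a solution with $W(x_0)=W_0$, holomorphic for $|\tau|<R$, such that $|W|\leq\eta$. For $|\tau|<R$, it is within $2^{-i}\eta$ of the $i$-th Picard iterate of $0$.

$(ii)$ If $F$ and $G$ are analytic in all their variables near a finite $\bar x\in[x_0,x_1]$, then $W$ extends analytically in $(x,\tau)$ to a neighborhood of $\{\bar x\}\times\{|\tau|<R\}$.
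\end{lemma}

\begin{proof}
Below, $C$ denotes constants which depend only on $M$. For $W=\sum_kW^{(k)}\tau^k$, let $\|W\|_a=\sum_k|W^{(k)}|a^k$. This norm is submultiplicative on scalar series.

Suppose that $\Psi(\tau,W)$ is holomorphic and bounded by $1$ for $|\tau|<4R$ and $|W|<r$. Its Taylor coefficients satisfy $|\Psi_{k\alpha}|\leq(4R)^{-k}r^{-|\alpha|}$. Hence, if $a\leq2R$ and $\|W\|_a,\|\tilde W\|_a\leq r/2$,
\begin{equation}\label{comp}
\|\Psi(\cdot,W)\|_a\leq C,\qquad\|\Psi(\cdot,W)-\Psi(\cdot,\tilde W)\|_a\leq Cr^{-1}\|W-\tilde W\|_a.
\end{equation}

Let $K_1$ be a large constant, fixed below, and put
$$a(x)=2R\exp\Big(-K_1\int_{x_0}^x\gamma\Big),\qquad b(x)=K_1\int_{x_0}^xh.$$
If $K\geq2K_1$, then $R\leq a(x)\leq2R$. We work in the Banach space of series with coefficients continuous in $x$ for which the following norm is finite:
$$[W]=\sup_xe^{-b}\|W\|_a+K_1\int_{x_0}^{x_1}e^{-b}\big(h\|W\|_a+\gamma\|\tau\pd_\tau W\|_a\big)dx.$$
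The Picard map is
$$\Tc W=e^{(x-x_0)M}W_0+\int_{x_0}^xe^{(x-x')M}\Nc(W)\,dx',\qquad\Nc(W)=F+G\,\pd_\tau W.$$

\noindent- \textit{The linear estimate.} The $k$-th coefficient of $\Tc W$ is bounded by $C\phi_k$, where $\phi_k=|W_0^{(k)}|+\int_{x_0}^x|\Nc^{(k)}|$. We have the identity
$$\frac d{dx}\big(e^{-b}a^k\phi_k\big)+K_1(h+k\gamma)\,e^{-b}a^k\phi_k=e^{-b}a^k|\Nc^{(k)}|.$$
Integrating in $x$ and summing over $k$, we obtain
\begin{equation}\label{lin}
[\Tc W]\leq C\Big(\|W_0\|_{2R}+\int e^{-b}\|\Nc(W)\|_a\,dx\Big).
\end{equation}
The same estimate, without the term $W_0$, holds for differences. In particular,
$$[\Tc0]\leq C\Big(\sup|W_0|+\int\varphi\Big).$$

\noindent- \textit{The contraction.} Suppose that $[W],[\tilde W]\leq\frac r2e^{-b(x_1)}$, and let $Z=W-\tilde W$. We apply the first bound in \eqref{comp} to $\pd_WF$ and to $G$, and the second to $G$. Since $a\geq1$, we have $\|\pd_\tau Z\|_a\leq\|\tau\pd_\tau Z\|_a$. Thus
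$$\|\Nc(W)-\Nc(\tilde W)\|_a\leq C\big(h\|Z\|_a+\gamma\|\tau\pd_\tau Z\|_a+r^{-1}\gamma\|Z\|_a\|\tau\pd_\tau\tilde W\|_a\big).$$
In the last term we use $\|Z\|_a\leq e^{b(x_1)}[Z]$. By \eqref{lin},
$$[\Tc W-\Tc\tilde W]\leq\frac C{K_1}\big(1+r^{-1}e^{b(x_1)}[\tilde W]\big)[Z]\leq\tfrac12[Z]$$
for a suitable $K_1$. If $K$ is large, then $2[\Tc0]\,e^{b(x_1)}\leq\eta/2\leq r/2$. So $\Tc$ is a contraction of the ball of radius $2[\Tc0]$. Since $|W|\leq e^{b(x_1)}[W]$ for $|\tau|<R$, this proves $(i)$.

For $(ii)$, the classical Cauchy--Kovalevskaya theorem gives a local analytic solution with data $W(\bar x,\cdot)$. Solutions which are $C^1$ in $x$ and holomorphic in $\tau$ are locally unique, in both directions of $x$ \cite{Nir,Nis}. So this solution coincides with $W$.
\end{proof}

\end{document}
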